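\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[section]{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ent}{\mathrm{H}}
\newcommand{\mi}{\mathrm{I}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inp}[2]{\langle#1,#2\rangle}
\newcommand{\ket}[1]{\lvert#1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Iterative thresholding simulation]{Iterative thresholding simulation of quantum computations with little magic}
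\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a quantum computation can be simulated classically in polynomial time whenever the states it passes through have little magic, however many non-Clifford gates it contains. It suffices that these states have polynomial stabilizer extent, or logarithmic stabilizer R\'enyi entropy of a fixed order $\alpha<1$. This range of $\alpha$ is optimal unless all of BQP is classically tractable. The method uses soft thresholding over the set of all stabilizer states. It also solves the guided ground state problem when the ground state has little magic.

\smallskip
\noindent\emph{Keywords.} classical simulation, stabilizer extent, stabilizer R\'enyi entropy, soft thresholding, polynomial Freiman--Ruzsa theorem

\smallskip
\noindent\emph{Mathematics Subject Classification.} Primary 81P68, 68Q12; Secondary 41A46, 11B30
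\end{abstract}

\maketitle

\section{Introduction}

This paper takes an idea from low-rank time integration and applies it to a question in quantum complexity. Bachmayr, Jin, Sachsenmaier and Vismara \cite{BJSV}, continuing \cite{BS17,BDS}, interleave the approximation of a Schr\"odinger evolution with soft thresholding of tensors. Since soft thresholding does not amplify earlier errors, their errors and ranks can be bounded by the effect that thresholding would have on the \emph{exact} solution. We replace elementary tensors by stabilizer states, and use this principle to prove that a superpolynomial quantum speed-up requires states with a large amount of magic.

\subsection{Simulation methods based on stabilizer states}

Entanglement and magic, or non-stabilizerness, are both regarded as necessary for quantum speed-ups. For entanglement this is a theorem about states. By Vidal's result \cite{Vidal} (see also \cite{JL}), a circuit is efficiently simulable if its intermediate states have polynomial Schmidt ranks, regardless of the number of entangling gates.

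For magic, the general results concern gates. Clifford circuits are efficiently simulable \cite{Gottesman,AG}, and the cost of the standard extensions is exponential in the number of non-Clifford gates \cite{AG,BG}, or is governed by a product of magic measures of the gates and inputs \cite{PWB,HC,BBC}. These bounds do not improve when later gates remove the magic created by earlier ones. In particular, the sparsification lemma of \cite{BBC} shortens a given stabilizer expansion according to the sum of the moduli of its coefficients, but it does not reduce this sum.

Adaptation to the actual state is possible in more special situations. One can exploit the exact stabilizer structure created by Pauli measurements \cite{BMB,APGP}. However, already the normalized sum of $\ket{0}^{\otimes n}$ and $\ket{+}^{\otimes n}$ has no nontrivial Pauli stabilizer for large $n$. One can also truncate in a fixed basis, as in Pauli propagation for observables \cite{WL} or in the truncated power method for ground states \cite{CWZ}.

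A related line of work concerns learning. The proof of the polynomial Freiman--Ruzsa conjecture \cite{GGMT} has led to a polynomial inverse theorem for stabilizer states \cite{AD24,ABD,BDH,MT}. States of bounded extent can be learned in quasi-polynomial time \cite{CGYZ,AD25,AD26}, and by the recent work of Arunachalam, Dutt, Grewal and Gupte \cite{ADGG}, in polynomial time. These are the closest precedents for our compression step. They are quantum algorithms that measure copies of the state.

To the best of our knowledge, the counterpart of Vidal's theorem has remained open, even for states of constant extent: \emph{is a computation classically simulable if all of its intermediate states have little magic?}

\subsection{Balancing expansion sizes and simulation errors}

We answer this question for two standard measures, the stabilizer extent $\xi$ of \cite{BBC} and the stabilizer R\'enyi entropies $M_\alpha$ of \cite{LOH}. Consider a computation of $T$ steps on $n$ qubits, possibly with intermediate measurements and classical control, and let $\psi_t$ be its state after $t$ steps. Suppose that for a fixed $\alpha<1$,
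\[
 \E\,\min\bigl\{\xi(\psi_t),\,2^{M_\alpha(\psi_t)}\bigr\}\le R\qquad\text{for all } t<T,
\]
where the expectation is over the measurement outcomes. Theorem \ref{thm:main} states that the outcomes can then be sampled classically, up to total variation distance $\varepsilon$, in time $\poly(n,T,R,1/\varepsilon)$. No expansions of the $\psi_t$ need to be supplied. In contrast, for $\alpha\ge1$ there are universal computations with $M_\alpha(\psi_t)\le3$ throughout (Proposition \ref{prop:sharp}). For ground state problems with a guiding state, only the magic of the ground state itself matters (Theorem \ref{thm:ground}). This extends the polynomial-time regime of \cite{CWZ} beyond sparsity in a fixed basis.

The main difficulty in transferring the approach of \cite{BJSV} is that there is no singular value decomposition for stabilizer states. Exact soft thresholding is an optimization over $2^{\Theta(n^2)}$ of them, and a short expansion may have no term in common with the long one that is stored. We isolate two properties of soft thresholding that suffice for stability, and show that they can be achieved in polynomial time. The size of the resulting expansion depends only on the threshold, so that it does not grow from step to step.

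\subsection{Outline and notation}

Section \ref{sec:prelim} fixes the setting. Section \ref{sec:scheme} describes the scheme and bounds its error, using a search routine that is constructed in Section \ref{sec:search}. In Section \ref{sec:cost} we relate the error bound to the magic of the exact states, and Section \ref{sec:ground} treats ground states. A combinatorial lemma is proved in Appendix \ref{app:pfr}.

Logarithms are to base two, and inner products are antilinear in the first argument. Constants in $O(\cdot)$ are absolute. Running times count operations on real numbers, including square roots, logarithms and coin tosses of given bias, at unit cost.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quantum programs}

We identify vectors in $(\mathbb C^2)^{\otimes n}$ with functions on $\F^n$, with Euclidean norm $\norm{\cdot}$. The Hermitian Pauli operators $P_x$ are indexed by $x\in\F^{2n}$, so that $P_xP_y=(-1)^{[x,y]}P_yP_x$ with the standard symplectic form $[\cdot,\cdot]$.

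A \emph{program} of length $T$ starts in $\psi_0=\ket{0}^{\otimes n}$. Step $t$ is given by at most $64$ operators $E_y$ with $\sum_yE_y^*E_y=I$, each a linear combination of at most $64$ distinct Pauli operators. The coefficients then have modulus at most one. These operators may depend on the earlier outcomes through a polynomial-time classical computation. The outcome $y_t=y$ occurs with probability $\norm{E_y\psi_{t-1}}^2$, and $\psi_t$ is the normalization of $E_{y_t}\psi_{t-1}$. The output is the \emph{record} $(y_1,\dots,y_T)$. This model includes arbitrary gates on three qubits, resets, and Pauli rotations and measurements of any weight.

\subsection{Stabilizer expansions and Pauli spectra}

Stabilizer states are the images of $\ket{0}^{\otimes n}$ under Clifford unitaries. Equivalently, they are the normalized joint eigenvectors of $\{P_x\colon x\in L\}$ for Lagrangian subspaces $L=L^\perp$. Each has constant modulus on its support, which is an affine subspace of $\F^n$. Projections onto eigenspaces of Pauli operators map stabilizer states to multiples of stabilizer states. Supports, amplitudes, inner products, the action of Clifford gates including phases, and a Clifford circuit that maps a given stabilizer state to $\ket{0}^{\otimes n}$ are all computable in time $\poly(n)$ \cite{AG,BBC}.

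An \emph{expansion} of $u$ is a representation $u=\sum_{i=1}^kc_i\phi_i$ with stabilizer states $\phi_i$. Its \emph{size} is $\max\{k,\sum_i\abs{c_i}\}$. The extent $\xi(u)$ is the minimum of $(\sum_i\abs{c_i})^2$ over all expansions. Thus $\xi^{1/2}$ is a norm, with dual norm
\[
 \norm{u}_*=\max\{\abs{\inp{\phi}{u}}\colon \phi\text{ a stabilizer state}\}.
\]

Let $\Xi_u(x)=2^{-n}\inp{u}{P_xu}^2$, and write $\Xi_u(B)=\sum_{x\in B}\Xi_u(x)$. This measure has total mass $\norm u^4$, and $\Xi_u(x)\le2^{-n}\norm u^4$. For a unit vector $\psi$, the stabilizer R\'enyi entropy is
\[
 M_\alpha(\psi)=\frac1{1-\alpha}\log\sum_{x\colon\Xi_\psi(x)>0}\Xi_\psi(x)^\alpha-n ,
\]
where $M_1+n$ is the Shannon entropy of $\Xi_\psi$. It is nonnegative and nonincreasing in $\alpha$. We set
\[
 \mu_\alpha(\psi)=\min\bigl\{\xi(\psi),2^{M_\alpha(\psi)}\bigr\}.
\]

Every operator $B$ satisfies $2^{-n}\sum_x(-1)^{[x,y]}P_xBP_x=\tr(P_yB)P_y$, as one checks for $B=P_z$. Taking $B=vv^*$ gives
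\begin{equation}\label{eq:fourier}
 2^{-n}\sum_x(-1)^{[x,y]}\abs{\inp{u}{P_xv}}^2=\inp{u}{P_yu}\inp{v}{P_yv}.
\end{equation}
Moreover, if $L$ is Lagrangian with joint eigenbasis $\mathcal B_L$, then Parseval's identity on $L$ gives
\begin{equation}\label{eq:lagr}
 \Xi_u(L)=\sum_{\phi\in\mathcal B_L}\abs{\inp{\phi}{u}}^4 .
\end{equation}
The next lemma is a version of a step in the known proofs of the inverse theorem \cite{ABD,BDH}.

\begin{lemma}[Passage to Lagrangian subspaces]\label{lem:lagr}
Let $\norm u\le1$, let $V\subseteq\F^{2n}$ be a subspace and $a\in\F^{2n}$. Every Lagrangian $L\supseteq V\cap V^\perp$ satisfies $\Xi_u(L)\ge2^n\abs V^{-1}\,\Xi_u(V+a)^3$.
\end{lemma}

\begin{proof}
Summing \eqref{eq:fourier} with $v=u$ over $y\in V+a$, we obtain
\begin{equation}\label{eq:poisson}
 \Xi_u(V+a)=2^{-n}\abs V\sum_{x\in V^\perp}(-1)^{[x,a]}\,\Xi_u(x).
\end{equation}
Hence $\Xi_u(V+a)\le\Xi_u(V)$. Let $V_0=V\cap V^\perp$, with $\abs{V_0}=2^j$ and $\abs V=2^{j+2k}$. After a Clifford conjugation, all $P_x$ with $x\in V$ act on the same $j+k$ qubits. With the reduced density matrix $\rho$ on these qubits,
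\[
 2^n\,\Xi_u(V)\le2^{j+k}\tr\rho^2\le(\abs{V_0}\abs V)^{1/2}.
\]
Applying \eqref{eq:poisson} to $V_0$ with $a=0$, and using $V\subseteq V_0^\perp$, we conclude that
\[
 \Xi_u(L)\ge\Xi_u(V_0)\ge2^{-n}\abs{V_0}\,\Xi_u(V)\ge2^n\abs V^{-1}\,\Xi_u(V)^3.\qedhere
\]
\end{proof}

\subsection{Soft thresholding}

Soft thresholding of a matrix subtracts from it the nearest point in a ball of the spectral norm. By analogy, let $\cS_\tau v=v-\Pi_\tau v$, where $\Pi_\tau$ is the Euclidean projection onto $\{r\colon\norm r_*\le\tau\}$. The \emph{discarded weight} of a unit vector $\psi$ is
\begin{equation}\label{eq:D}
 D_\tau(\psi)=1-\norm{\cS_\tau\psi}^2=\max_{\norm r_*\le\tau}\bigl(2\Re\inp r\psi-\norm r^2\bigr).
\end{equation}
The maximum is attained at $r=\Pi_\tau\psi$, which has norm at most one.

We do not attempt to evaluate $\cS_\tau$. Instead, we call $w$ a \emph{$\tau$-thresholding} of $v$ if
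\begin{equation}\label{eq:adm}
 \norm{v-w}_*\le\tau\qquad\text{and}\qquad\Re\inp{w}{v-w}\ge0 .
\end{equation}
The vector $\cS_\tau v$ has both properties. They imply the following substitute for the non-expansiveness used in \cite{BJSV}.

\begin{lemma}[Stability]\label{lem:stab}
Let $w$ be a $\tau$-thresholding of $v$ and $r=v-w$. Then $\norm w^2+\norm r^2\le\norm v^2$, and for every $u$,
\begin{equation}\label{eq:stab}
 \norm{w-u}^2\le\norm{v-u}^2+2\Re\inp ru-\norm r^2 .
\end{equation}
If $v$ and $\psi$ are unit vectors, then $\abs{\inp r\psi}^2\le D_\tau(\psi)$.
\end{lemma}

\begin{proof}
Expanding $\norm{(w-u)+r}^2$ and using $\Re\inp wr\ge0$ gives \eqref{eq:stab}. The first assertion is the case $u=0$. For the last one, insert $\inp r\psi\,r$ in \eqref{eq:D} and use $\norm r\le1$.
\end{proof}

\section{Iterative thresholding simulation scheme}\label{sec:scheme}

\subsection{Construction of the method}

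The scheme relies on the following routine, whose construction is postponed to Section \ref{sec:search}. It is essential that the overlap it guarantees does not depend on the size $K$ of the input.

\begin{prop}[Search]\label{prop:search}
There are an absolute constant $C_1\ge1$ and a randomized algorithm with the following property. Given $\tau,\delta\in(0,\frac12]$ and an expansion of size at most $K$ of a vector $r$ with $\norm r\le1$, it returns a stabilizer state $\phi$ in time $\poly(n,K,1/\tau,\log(1/\delta))$. If $\norm r_*\ge\tau$, then $\abs{\inp\phi r}\ge\tau^{C_1}$ with probability at least $1-\delta$.
\end{prop}

We obtain a thresholding by applying scalar soft thresholding in one direction at a time. Greedy decompositions from such a search routine are a known device \cite{TW,AD25,AD26}, and rescaling steps appear in \cite{Petrova}. Here the shrinkage controls the coefficients, and the rescaling gives the second condition in \eqref{eq:adm}.

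\begin{prop}[Thresholding]\label{prop:thresh}
Given $\tau,\delta\in(0,\frac12]$ and an expansion of size at most $K$ of a unit vector $v$, one can compute in time $\poly(n,K,1/\tau,\log(1/\delta))$ an expansion of size at most $4\tau^{-2C_1}$ of a vector $w$ with $\norm w\le1$. With probability at least $1-\delta$, it is a $\tau$-thresholding of $v$.
\end{prop}

\begin{proof}
Let $\beta=\frac12\tau^{C_1}$. For the current expansion of $w$, let $\ell$ be the sum of the moduli of its coefficients, and set $J=\frac12\norm{v-w}^2+\beta\ell$. Start with the empty expansion, for which $J=\frac12$, and repeat the following steps.
\begin{enumerate}
\item Apply Proposition \ref{prop:search} to $v-w$, obtaining $\phi$. Let $b=\inp{\phi}{v-w}$, and stop if $\abs b<2\beta$.
\item Append the term $(1-\beta/\abs b)\,b\,\phi$ to $w$.
\item Multiply all coefficients by the factor $\lambda\ge0$ that minimizes $J$.
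\end{enumerate}
Step (2) decreases $J$ by $\frac12(\abs b-\beta)^2\ge\frac12\beta^2$, and step (3) does not increase it. Hence at most $\beta^{-2}$ terms are appended, and $\norm{v-w}\le1$ and $\ell\le1/(2\beta)$ hold throughout. This gives the bounds on size and time.

After step (2) we have $J<\frac12$, so the minimizer in step (3) is positive. Stationarity in $\lambda$ then gives $\Re\inp{w}{v-w}=\beta\ell\ge0$ for the rescaled expansion. This inequality also holds initially, and it implies $\norm w\le1$. Finally, give each search the failure probability $\delta/(\beta^{-2}+1)$. If none of them fails, then the stopping criterion implies $\norm{v-w}_*<\tau$.
\end{proof}

The simulation is stated in Algorithm \ref{alg:sim}. The weight removed by thresholding is treated as the probability of an additional output $\bot$. This allows us to analyze the scheme in terms of unnormalized vectors, so that conditioning on measurement outcomes does not amplify errors.

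\begin{algorithm}
\caption{Simulation by thresholded stabilizer expansions}\label{alg:sim}
\begin{algorithmic}[1]
\Require A program of length $T$ on $n$ qubits, and $\tau\in(0,\frac12]$.
\State $v\gets\ket{0}^{\otimes n}$
\For{$t=1,\dots,T$}
\State Determine the operators $E_y$ of step $t$ from $y_1,\dots,y_{t-1}$
\State Draw $y_t=y$ with probability $\norm{E_yv}^2$
\State \textbf{if} $t=T$ \textbf{then return} $(y_1,\dots,y_T)$
\State \textbf{if} $\norm{E_{y_t}v}^2<\tau$ \textbf{then return} $\bot$ \label{line:small1}
\State Compute a $\tau^2$-thresholding $w$ of $E_{y_t}v/\norm{E_{y_t}v}$ \Comment{Proposition \ref{prop:thresh}, $\delta=\tau$} \label{line:thr}
\State With probability $1-\norm w^2$, \textbf{return} $\bot$
\State \textbf{if} $\norm w^2<\tau$ \textbf{then return} $\bot$ \label{line:small2}
\State $v\gets w/\norm w$
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Accuracy bounds}

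The following bound holds for every program. It involves only the exact states.

\begin{prop}[Global error bound]\label{prop:error}
Algorithm \ref{alg:sim} runs in time $\poly(n,T,1/\tau)$. The total variation distance between its output and the record of the program is at most
\[
 2\Bigl(\sum_{t<T}\E\,D_\tau(\psi_t)+2T\tau\Bigr)^{1/2}+66\,T\tau .
\]
\end{prop}

\begin{proof}
Each $w$ has an expansion of size $\tau^{-O(1)}$. Applying $E_y$ increases the size by a factor of at most $64$, and each normalization by a factor of at most $\tau^{-1/2}$. Thus all expansions have size $\tau^{-O(1)}$, which gives the running time.

Consider an idealized scheme in which lines \ref{line:small1} and \ref{line:small2} are omitted, and any incorrect result in line \ref{line:thr} is replaced by a correct one. In each step, the three modifications take effect with probabilities at most $64\tau$, $\tau$ and $\tau$, respectively. This accounts for the term $66\,T\tau$, and it remains to analyze the idealized scheme.

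Assign independent random seeds for line \ref{line:thr} to all partial records $\mathbf y=(y_1,\dots,y_t)$, and condition on these seeds. Then $w=w_{\mathbf y}$ is determined by $\mathbf y$. With $\mathbf y'=(y_1,\dots,y_{t-1})$, define
\[
 u_{\mathbf y}=E_{y_t}u_{\mathbf y'},\qquad z_{\mathbf y}=E_{y_t}v_{\mathbf y'},\qquad v_{\mathbf y}=\norm{z_{\mathbf y}}\,w_{\mathbf y},
\]
starting from $u_\emptyset=v_\emptyset=\psi_0$. If $z_{\mathbf y}=0$ or $t=T$, we set $v_{\mathbf y}=z_{\mathbf y}$. The program produces $\mathbf y$ with probability $\norm{u_{\mathbf y}}^2$. By induction, the scheme completes step $t$ with record $\mathbf y$ with probability $\norm{v_{\mathbf y}}^2$.

Let $e_t^2=\sum_{\mathbf y}\norm{v_{\mathbf y}-u_{\mathbf y}}^2$, summed over the records of length $t$. From $\sum_yE_y^*E_y=I$ we obtain
\begin{equation}\label{eq:iso}
 \sum_{\mathbf y}\norm{z_{\mathbf y}-u_{\mathbf y}}^2=e_{t-1}^2,\qquad\sum_{\mathbf y}\norm{z_{\mathbf y}}^2\le1 .
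\end{equation}
Fix $\mathbf y$ with $t<T$, and write $a=\norm{u_{\mathbf y}}$, $\zeta=\norm{z_{\mathbf y}}$ and $r=z_{\mathbf y}-v_{\mathbf y}$. Then $v_{\mathbf y}$ is a $\tau^2\zeta$-thresholding of $z_{\mathbf y}$. Lemma \ref{lem:stab} gives $\norm r\le\zeta$ and
\[
 \norm{v_{\mathbf y}-u_{\mathbf y}}^2-\norm{z_{\mathbf y}-u_{\mathbf y}}^2\le2\Re\inp{r}{u_{\mathbf y}}-\norm r^2 .
\]
If $0<\tau\zeta\le a$, then $\norm{r/a}_*\le\tau$, and the right-hand side is at most $a^2D_\tau(u_{\mathbf y}/a)$ by \eqref{eq:D}. Otherwise it is at most $2a\zeta\le2\tau\zeta^2$. Summing over $\mathbf y$ and using \eqref{eq:iso}, we arrive at
\[
 e_t^2\le e_{t-1}^2+\E\,D_\tau(\psi_t)+2\tau\quad(t<T),\qquad e_T=e_{T-1}.
\]
Since $e_0=0$, and since the total variation distance equals
\[
 \sum_{\mathbf y}\bigl(\norm{u_{\mathbf y}}^2-\norm{v_{\mathbf y}}^2\bigr)_+\le2\sum_{\mathbf y}\norm{u_{\mathbf y}}\norm{u_{\mathbf y}-v_{\mathbf y}}\le2e_T,
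\]
the statement follows by averaging over the seeds.
\end{proof}

\section{Search for correlated stabilizer states}\label{sec:search}

To prove Proposition \ref{prop:search}, we use the given expansion to reduce the problem to logarithmically many qubits, where the entire Pauli spectrum can be tabulated. Both stages use the following lemma. It is an algorithmic form of the theorem of \cite{GGMT}. Polynomial-time results of this kind are due to \cite{ADGG}, and we claim no novelty for the lemma. Appendix \ref{app:pfr} gives a short direct proof for the explicitly listed sets that are needed here.

\begin{lemma}[Dense affine subspaces]\label{lem:cover}
There is an absolute constant $C_2$ such that the following holds. Given a list $A\subseteq\F^n$, a number $N\ge\max\{1,\abs A\}$ and $\kappa,\delta\in(0,\frac12]$, one can compute in time $\poly(n,N,1/\kappa,\log(1/\delta))$ a list of affine subspaces, each of cardinality at most $\kappa^{-C_2}N$. With probability at least $1-\delta$, for every affine subspace $U$ with $\abs U\le N$ and $\abs{A\cap U}\ge\kappa N$, some $V$ in the list satisfies $\abs{A\cap U\cap V}\ge\kappa^{C_2}N$.
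\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:search}]
The procedure below makes a bounded number of choices, each among polynomially many options. The algorithm tries all of them and returns the candidate with the largest overlap with $r$, or $\ket0^{\otimes n}$ if there is no candidate. It thus suffices to exhibit one successful sequence of choices. This sequence uses Lemma \ref{lem:cover} twice, each time with failure probability $\delta/2$.

Let $r=\sum_ic_i\phi_i$ be the given expansion, and let $\phi$ be a stabilizer state with $\abs{\inp\phi r}\ge\tau$.

\emph{Step 1: a basis in which $\phi$ is sparse.} Choose $i$ with $\abs{\inp{\phi}{\phi_i}}\ge\tau/K$. After applying a Clifford unitary to all vectors, we may assume that $\phi_i=\ket0^{\otimes n}$. The support $U$ of $\phi$ is then a linear subspace, and $\abs U=\abs{\phi(0)}^{-2}\le K^2/\tau^2$. Choose $q=\abs U$ among the powers of two in this range, and let
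\[
 A=\bigl\{x\in\F^n\colon\abs{r(x)}\ge\tfrac12\tau q^{-1/2}\bigr\},\qquad\text{so that }\abs A\le4q/\tau^2 .
\]
For each $x\in A$ there is a $j$ with $\abs{\phi_j(x)}\ge\tau q^{-1/2}/(2K)$, and the support of this $\phi_j$ has at most $4K^2q/\tau^2$ points. We can therefore list $A$ by evaluating $r$ on all supports of at most this cardinality. By the definition of $A$,
\begin{equation}\label{eq:light}
 \sum_{x\in U\setminus A}\abs{\phi(x)}\abs{r(x)}\le\frac\tau2 .
\end{equation}
The points of $A\cap U$ hence contribute at least $\tau/2$ to $\abs{\inp\phi r}$, and the Cauchy--Schwarz inequality gives $\abs{A\cap U}\ge\tau^2q/4$.

\emph{Step 2: reduction to few qubits.} Apply Lemma \ref{lem:cover} to $A$ with $N=4q/\tau^2$ and $\kappa=\tau^4/16$. Choose the member of the list that it provides for $U$, and let $W$ be the linear subspace parallel to it. Then $\abs W\le\tau^{-O(1)}q$ and $\abs{W\cap U}\ge\tau^{O(1)}q$. Consequently, $U$ meets at most $\tau^{-O(1)}$ cosets of $W$. By \eqref{eq:light}, those that do not meet $A$ contribute at most $\tau/2$ to $\abs{\inp\phi r}$. We can thus choose $a\in A$ such that
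\[
 \abs{\inp{1_{a+W}\,\phi}{r}}\ge\sigma:=\tau^{C}
\]
with an absolute constant $C\ge1$. Multiplication by $1_{a+W}$ is a product of Pauli projections, so $1_{a+W}\,\phi$ is a multiple of a stabilizer state and has norm at most one.

Let $m=\dim W$. An affine bijection of $\F^n$, which acts as a Clifford unitary, maps $a+W$ to $\F^m\times\{0\}$. It turns the restriction of $r$ to $a+W$ into an $m$-qubit vector $f$ with $\norm f\le1$ and $\norm f_*\ge\sigma$. Conversely, extension by zero maps any $m$-qubit stabilizer state $\phi'$ to an $n$-qubit stabilizer state whose inner product with $r$ is $\inp{\phi'}{f}$. Since $2^m\le\poly(K,1/\tau)$, we can tabulate $f$ and $\Xi_f$.

\emph{Step 3: search on few qubits.} By \eqref{eq:lagr}, there is a Lagrangian $L\subseteq\F^{2m}$ with $\Xi_f(L)\ge\sigma^4$. Let
\[
 B=\{x\in\F^{2m}\colon\Xi_f(x)\ge\sigma^42^{-m-1}\},\qquad\text{so that }\abs B\le2^{m+1}\sigma^{-4}.
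\]
As $\abs L=2^m$, we have $\Xi_f(B\cap L)\ge\sigma^4/2$, and thus $\abs{B\cap L}\ge\sigma^42^{m-1}$. Apply Lemma \ref{lem:cover} to $B$ with $N=2^{m+1}\sigma^{-4}$ and $\kappa=\sigma^8/4$. Its list contains a coset $V+b$ of a subspace $V$ with
\[
 \abs V\le\sigma^{-O(1)}2^m,\qquad\Xi_f(V+b)\ge\sigma^42^{-m-1}\abs{B\cap(V+b)}\ge\sigma^{O(1)} .
\]
Choose this coset, and extend $V\cap V^\perp$ to an arbitrary Lagrangian $L'$. Lemma \ref{lem:lagr} gives $\Xi_f(L')\ge\sigma^{O(1)}$. By \eqref{eq:lagr} and $\norm f\le1$, one of the $2^m$ states $\phi'\in\mathcal B_{L'}$ satisfies
\[
 \abs{\inp{\phi'}{f}}^2\ge\Xi_f(L')\ge\tau^{O(1)} .
\]
Extending it by zero and undoing the Clifford unitaries yields the required candidate.
\end{proof}

\section{Cost estimates with respect to exact states}\label{sec:cost}

\subsection{Discarded weight and magic}

For tensors, the effect of thresholding is read off from the decay of singular values. The next proposition plays this role for the Pauli spectrum.

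\begin{prop}\label{prop:D}
Let $\psi$ be a unit vector and $\tau\in(0,1)$.
\begin{enumerate}
\item[\rm(i)] For every vector $u$, we have $D_\tau(\psi)\le\norm{\psi-u}^2+2\tau\,\xi(u)^{1/2}$.
\item[\rm(ii)] There are absolute constants $c,C_3>0$ such that $D_\tau(\psi)\le C_3\bigl(\tau^c\mu_\alpha(\psi)\bigr)^{1-\alpha}$ for all $\alpha\in[0,1)$.
\end{enumerate}
\end{prop}

The proof needs two auxiliary results on the quantity
\[
 G(r)=2^{-n}\sum_x\inp{r}{P_xr}^4,
\]
which is the eighth power of the Gowers $U^3$ norm \cite[Lemma 3.3]{AD24}. The first is the inverse theorem of \cite{ABD,BDH,MT}: there are absolute constants $c_0>0$ and $C_0\ge1$ such that every unit vector $r$ satisfies
\begin{equation}\label{eq:inverse}
 \norm r_*^2\ge c_0\,G(r)^{C_0}.
\end{equation}
The two sides are homogeneous of degrees $2$ and $8C_0$, so \eqref{eq:inverse} also holds for $\norm r\le1$. The second result allows us to apply it to the discarded vector.

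\begin{lemma}\label{lem:pair}
Let $\psi$ be a unit vector, $a_x=\inp{\psi}{P_x\psi}$, $s>0$ and $\omega_s=\Xi_\psi(\{x\colon a_x^2<s\})$. Then for every $r$,
\[
 \abs{\inp r\psi}\le\omega_s^{1/2}\norm r+s^{-1/4}G(r)^{1/8}.
\]
\end{lemma}

\begin{proof}
The operator $B=2^{-n}\sum_{a_x^2<s}a_xP_x$ has Hilbert--Schmidt norm $\omega_s^{1/2}$. Since $\psi\psi^*=2^{-n}\sum_xa_xP_x$,
\[
 \inp r\psi=\inp{r}{B\psi}+2^{-n}\sum_{a_x^2\ge s}a_x\inp{r}{P_x\psi}.
\]
The first term is bounded by $\omega_s^{1/2}\norm r$. To the second we apply H\"older's inequality with exponents $\frac43$ and $4$. On the one hand,
\[
 2^{-n}\sum_{a_x^2\ge s}\abs{a_x}^{4/3}\le s^{-1/3}\,2^{-n}\sum_xa_x^2=s^{-1/3}.
\]
On the other hand, Parseval's identity for the transform in \eqref{eq:fourier} gives
\[
 2^{-n}\sum_x\abs{\inp{r}{P_x\psi}}^4=2^{-n}\sum_y\inp{r}{P_yr}^2a_y^2\le G(r)^{1/2}G(\psi)^{1/2}\le G(r)^{1/2}.\qedhere
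\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:D}]
Let $r$ be the maximizer in \eqref{eq:D}, so that $\norm r\le1$ and $\norm r_*\le\tau$. Part (i) follows from $\abs{\inp ru}\le\tau\xi(u)^{1/2}$ and $2\Re\inp{r}{\psi-u}-\norm r^2\le\norm{\psi-u}^2$. Taking $u=\psi$, and using $\xi(\psi)\ge1$ and $D_\tau\le1$, we obtain
\[
 D_\tau(\psi)\le2\min\{1,\tau\xi(\psi)\}\le2(\tau\xi(\psi))^{1-\alpha}.
\]

It remains to prove (ii) with $2^{M_\alpha}$ in place of $\mu_\alpha$, for some $c\le1$. Let $c=1/(8C_0)$ and $s=\tau^c$. By \eqref{eq:inverse}, $G(r)^{1/8}=O(s^2)$, and Lemma \ref{lem:pair} gives
\[
 D_\tau(\psi)\le2\omega_s^{1/2}\norm r-\norm r^2+O(s)\le\omega_s+O(s).
\]
We have $2^{(1-\alpha)M_\alpha(\psi)}=\sum_{a_x\ne0}\Xi_\psi(x)\,(a_x^2)^{\alpha-1}$, so Markov's inequality yields $\omega_s\le(s\,2^{M_\alpha(\psi)})^{1-\alpha}$. Since $M_\alpha\ge0$ and $s<1$, the same expression bounds $s$.
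\end{proof}

\begin{remark}[Approximate stabilizer rank]
Apply Proposition \ref{prop:thresh} to any expansion of $\psi$, and use \eqref{eq:stab} with $u=v=\psi$. This gives an expansion of size $\tau^{-O(1)}$ with squared error at most $D_\tau(\psi)$. Hence for fixed $\alpha<1$, every state is within distance $\varepsilon$ of a combination of $\poly(2^{M_\alpha},1/\varepsilon)$ stabilizer states, independently of $n$. This parallels the approximation theorem of Verstraete and Cirac for matrix product states \cite{VC}.
\end{remark}

\subsection{Global cost bounds}

Combining the above estimates gives the main result.

\begin{theorem}\label{thm:main}
Fix $\alpha\in[0,1)$. There is a randomized classical algorithm that, given a program of length $T$ on $n$ qubits, $R\ge1$ and $\varepsilon\in(0,1)$, runs in time $\poly(n,T,R,1/\varepsilon)$. If
\[
 \E\,\min\bigl\{\xi(\psi_t),\,2^{M_\alpha(\psi_t)}\bigr\}\le R\qquad\text{for all }t<T,
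\]
then its output is within total variation distance $\varepsilon$ of the record of the program.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:D}(ii) and Jensen's inequality, $\E\,D_\tau(\psi_t)\le C_3(\tau^cR)^{1-\alpha}$. Run Algorithm \ref{alg:sim} with the largest $\tau$ such that
\[
 C_3T(\tau^cR)^{1-\alpha}\le\frac{\varepsilon^2}{32}\qquad\text{and}\qquad T\tau\le\frac{\varepsilon^2}{132}.
\]
Then $1/\tau\le\poly(T,R,1/\varepsilon)$, and each of the two terms in Proposition \ref{prop:error} is at most $\varepsilon/2$.
\end{proof}

The result is stable under perturbations. If each $\psi_t$ is only within distance $\delta_t$ of a vector of extent at most $R$, then Proposition \ref{prop:D}(i) gives the error bound $\varepsilon+2(\sum_{t<T}\delta_t^2)^{1/2}$ in polynomial time. The theorem also covers states of stabilizer rank $O(\log n)$, since a state of stabilizer rank $k$ has extent $2^{O(k)}$ \cite[Theorem 1.2]{Dutt}.

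\begin{remark}[Entanglement]
Van den Nest \cite{VdN} suggested that Vidal's theorem might hold for R\'enyi entanglement entropies $S_\alpha$ with $\alpha<1$. This is an easier instance of the same argument; related truncation estimates appear in \cite{LVV,Kim}. By monotonicity we may assume $\alpha\ge\frac12$. Store $v$ as a tensor train, and after each step apply the matrix soft thresholding of \cite{BS17,BJSV} at each of the $n-1$ cuts, regarding these as separate idle steps. With threshold $\tau^2$, this leaves rank at most $\tau^{-4}$ at the cut. It increases no other rank, since it can be realized by an operator on either side of the cut.

The proof of Proposition \ref{prop:error} applies with $\norm\cdot_*$ replaced by the spectral norm at the current cut. In terms of the Schmidt coefficients $\sigma_k$,
\[
 D_\tau\le\sum_k\min\{\sigma_k^2,2\tau\sigma_k\}\le(4\tau^22^{S_\alpha})^{1-\alpha}.
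\]
Hence the conclusion of Theorem \ref{thm:main} also holds if $\E\,2^{S_\alpha}\le R$ at all times and cuts.
\end{remark}

\subsection{Optimality of the range of orders}

For $\alpha\ge1$, and thus for the commonly used entropy $M_2$, Theorem \ref{thm:main} would give classical polynomial-time algorithms for all of BQP, even with constant $R$ and $\varepsilon$. The construction runs the computation in a branch of small amplitude, as in \cite{VdN}, and accumulates its result coherently, in the spirit of \cite{MJ}.

\begin{prop}\label{prop:sharp}
Every problem in {\rm BQP} is decided with error $o(1)$ by a uniform family of polynomial-length programs, consisting of unitary gates and one final measurement, such that for all sufficiently long inputs, $M_\alpha(\psi_t)\le3$ for all $t<T$ and $\alpha\ge1$.
\end{prop}

\begin{proof}
For an input of length $\ell$ with answer $f\in\{0,1\}$, take a circuit $Q$ of two-qubit gates on $n-2\ge\ell$ qubits that writes $f$ to its first qubit with error at most $2^{-\ell}$. Then $Q'=Q^{-1}Z_1Q$ multiplies $\ket{0\cdots0}$ by $(-1)^f$, up to an error $O(2^{-\ell/2})$ in norm. Add two qubits $a$ and $b$, and prepare $a$ in the state $\ket+$. With $\theta=1/n$, one round consists of the following operations:
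\begin{enumerate}
\item $e^{-i\theta Y}$ on $b$, controlled by $a$;
\item the gates of $Q'$, each controlled by $b$;
\item $e^{i\theta Y}$ on $b$, controlled by $a$, followed by $\diag(1,i)$ on $b$.
\end{enumerate}
We perform $\lfloor\pi/(2\theta^2)\rfloor$ rounds. The errors of $Q'$ add up to an amount exponentially small in $\ell$, which we absorb in the terms $O(\theta)$ below.

For $a=0$, nothing happens. For $a=1$, a round acts on $b$ as $U_f=\diag(1,i)\,e^{i\theta Y}Z^fe^{-i\theta Y}$. The matrix $U_0$ fixes $\ket0$. The matrix $U_1=\diag(1,-i)+O(\theta)$ has determinant $-i$ and trace $(1-i)\cos2\theta$. It therefore has an eigenvalue $e^{i\nu}$ with $\nu=2\theta^2+O(\theta^4)$, whose eigenvector is $\ket0+O(\theta)$. Hence $U_1^j\ket0=e^{ij\nu}\ket0+O(\theta)$ uniformly in $j$. After the last round, the branch $a=1$ has acquired the phase $(-1)^f$ up to $O(\theta)$, and measuring $X$ on $a$ reveals $f$.

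At all earlier times, the component with $b=1$ has norm $O(\theta)$. Thus $\psi_t$ is within $O(\theta)$ of a state $\psi'=\chi\otimes\ket{0\cdots0}$, where $\chi$ is a state of $a$. The measure $\Xi_{\psi'}$ is supported on a set $V$ of $2^{n+1}$ points. The mass of $\Xi_{\psi_t}$ outside $V$ is at most the squared Hilbert--Schmidt norm of $\psi_t\psi_t^*-\psi'\psi'^*$, which is $O(\theta^2)$. Conditioning on membership in $V$ gives
\[
 M_1(\psi_t)+n\le1+(n+1)+2n\cdot O(\theta^2),
\]
so that $M_\alpha(\psi_t)\le M_1(\psi_t)\le2+O(1/n)$.
\end{proof}

\section{Guided ground state problems}\label{sec:ground}

Estimating a ground state energy to inverse polynomial accuracy is BQP-hard, even given a guiding state of polynomial support \cite{GLG}. Chandra, Wang and Zhang \cite{CWZ} showed that it is classically tractable if the ground state $\psi$ has polynomial $\ell^1$ norm in the computational basis. Since $\xi(\psi)\le\norm\psi_{\ell^1}^2$, and the ratio can be as large as $2^n$, the following result covers a larger class of states. We use their progress argument, with Proposition \ref{prop:thresh} in place of coordinate truncation.

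\begin{theorem}\label{thm:ground}
Fix $\alpha\in[0,1)$ and let $\varepsilon,\gamma,\delta\in(0,\frac12]$. Let $H=\sum_{j=1}^Kh_jP_{x_j}$ with real $h_j$ and $\sum_j\abs{h_j}\le1$ have smallest eigenvalue $\lambda_0$, and let the unit vector $g$ be given by an expansion of size at most $K$. Suppose that some normalized ground state $\psi$ satisfies $\abs{\inp\psi g}\ge\gamma$ and $\mu_\alpha(\psi)\le R$. Then in time $\poly(n,K,R,1/\gamma,1/\varepsilon,\log(1/\delta))$ one can compute, with probability at least $1-\delta$, an expansion of a unit vector $v$ with $\inp v{Hv}\le\lambda_0+\varepsilon$.
\end{theorem}

\begin{proof}
Let $A=(2I-H)/3$ and $\lambda=(2-\lambda_0)/3\le1$, so that $\frac13I\le A\le\lambda I$. By Proposition \ref{prop:D}(ii), we can choose $\tau\le\frac12$ with $1/\tau\le\poly(R,1/\gamma,1/\varepsilon)$ and $D_\tau(\psi)^{1/2}\le\gamma\varepsilon/12$. Starting from $v_0=g$, let $w_j$ be a $\tau$-thresholding of $z_j=Av_j/\norm{Av_j}$, and set $v_{j+1}=w_j/\norm{w_j}$. Write $p_j=\abs{\inp{\psi}{v_j}}$.

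Suppose that $p_j\ge\gamma$ and $\inp{v_j}{Hv_j}>\lambda_0+\varepsilon$. Then
\[
 \norm{Av_j}^2\le\lambda\inp{v_j}{Av_j}\le\lambda^2(1-\varepsilon/3),
\]
and hence $\abs{\inp{\psi}{z_j}}\ge(1+\varepsilon/6)p_j$. Lemma \ref{lem:stab} gives
\[
 p_{j+1}\ge\abs{\inp{\psi}{w_j}}\ge(1+\varepsilon/6)p_j-\gamma\varepsilon/12\ge(1+\varepsilon/12)p_j .
\]
In particular, $\norm{w_j}\ge\gamma$. As $p_j\le1$, one of the first $O(\varepsilon^{-1}\log(1/\gamma))$ iterates has energy at most $\lambda_0+\varepsilon$, and this happens before any normalization by a factor larger than $1/\gamma$ is needed.

We perform this number of steps, stopping early if $\norm{w_j}<\gamma$, and return the iterate of lowest energy. All expansions have size $\poly(K,1/\tau,1/\gamma)$. The failure probability $\delta$ is divided among the calls to Proposition \ref{prop:thresh}.
\end{proof}

If $\lambda_0$ is simple with spectral gap $\Delta$, then the output also satisfies $\abs{\inp\psi v}^2\ge1-\varepsilon/\Delta$.

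\section{Conclusion}

We have shown that the cost of classically simulating a quantum computation is polynomial in the stabilizer extent of its intermediate states, and in $2^{M_\alpha}$ for each fixed $\alpha<1$. For $\alpha\ge1$, constant entropy already permits universal computation. As in \cite{BJSV}, the stability of thresholding makes it possible to impose assumptions on the exact evolution alone.

The exponents that result from the additive combinatorics are very large, and we make no claim of practical efficiency. Any better search routine can be inserted without changing the error analysis. Two cases are not settled here: states of polynomial stabilizer rank with no bound on the coefficients, and mixed states of little magic whose pure-state trajectories have a large amount of it.

\begin{thebibliography}{99}\small

\bibitem{AG} S. Aaronson and D. Gottesman. Improved simulation of stabilizer circuits. \emph{Phys. Rev. A}, 70:052328, 2004.

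\bibitem{ABD} S. Arunachalam, S. Bravyi, and A. Dutt. A note on polynomial-time tolerant testing stabilizer states. arXiv:2410.22220.

\bibitem{AD24} S. Arunachalam and A. Dutt. Polynomial-time tolerant testing stabilizer states. arXiv:2408.06289.

\bibitem{AD25} S. Arunachalam and A. Dutt. Learning stabilizer structure of quantum states. arXiv:2510.05890.

\bibitem{AD26} S. Arunachalam and A. Dutt. Tomography of quantum states with bounded extent. arXiv:2606.07425.

\bibitem{ADGG} S. Arunachalam, A. Dutt, S. Grewal, and A. Gupte. Marton's conjecture in polynomial time. arXiv:2609.20771.

\bibitem{APGP} K. Aziz, H. Pan, M. J. Gullans, and J. H. Pixley. Classical simulations of low magic quantum dynamics. arXiv:2508.20252.

\bibitem{BDS} M. Bachmayr, M. Dolbeault, and P. Sachsenmaier. Iterative thresholding low-rank time integration. Preprint, 2025.

\bibitem{BJSV} M. Bachmayr, T. Jin, P. Sachsenmaier, and F. Vismara. Iterative thresholding low-rank time integration for high-dimensional problems. arXiv preprint, August 2026.

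\bibitem{BS17} M. Bachmayr and R. Schneider. Iterative methods based on soft thresholding of hierarchical tensors. \emph{Found. Comput. Math.}, 17, 2017.

\bibitem{BDH} Z. Bao, P. van Dordrecht, and J. Helsen. Tolerant testing of stabilizer states with a polynomial gap via a generalized uncertainty relation. In \emph{Proc. STOC}, 2025.

\bibitem{BMB} M. Bejan, C. McLauchlan, and B. B\'eri. Dynamical magic transitions in monitored Clifford+T circuits. arXiv:2312.00132.

\bibitem{BBC} S. Bravyi, D. Browne, P. Calpin, E. Campbell, D. Gosset, and M. Howard. Simulation of quantum circuits by low-rank stabilizer decompositions. \emph{Quantum}, 3:181, 2019.

\bibitem{BG} S. Bravyi and D. Gosset. Improved classical simulation of quantum circuits dominated by Clifford gates. \emph{Phys. Rev. Lett.}, 116:250501, 2016.

\bibitem{CWZ} S. L. Chandra, D. Wang, and C. Zhang. Ground state energy estimation and preparation by the truncated power method. arXiv:2610.05627.

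\bibitem{CGYZ} S. Chen, W. Gong, Q. Ye, and Z. Zhang. Stabilizer bootstrapping: a recipe for efficient agnostic tomography and magic estimation. In \emph{Proc. STOC}, 2025.

\bibitem{Dutt} A. Dutt. A note on tomography of states with low stabilizer rank. arXiv:2610.03658.

\bibitem{GLG} S. Gharibian and F. Le Gall. Dequantizing the quantum singular value transformation: hardness and applications to quantum chemistry and the quantum PCP conjecture. \emph{SIAM J. Comput.}, 52, 2023.

\bibitem{Gottesman} D. Gottesman. The Heisenberg representation of quantum computers. arXiv:quant-ph/9807006.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners, and T. Tao. On a conjecture of Marton. \emph{Ann. of Math.}, 201, 2025. arXiv:2311.05762.

\bibitem{HC} M. Howard and E. Campbell. Application of a resource theory for magic states to fault-tolerant quantum computing. \emph{Phys. Rev. Lett.}, 118:090501, 2017.

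\bibitem{JL} R. Jozsa and N. Linden. On the role of entanglement in quantum-computational speed-up. \emph{Proc. R. Soc. Lond. A}, 459, 2003.

\bibitem{Kim} D. Kim et al. Spectral small-incremental-entangling: breaking quasi-polynomial complexity barriers in long-range interacting systems. arXiv:2509.12014.

\bibitem{LVV} Z. Landau, U. Vazirani, and T. Vidick. A polynomial-time algorithm for the ground state of 1D gapped local Hamiltonians. arXiv:1307.5143.

\bibitem{LOH} L. Leone, S. F. E. Oliviero, and A. Hamma. Stabilizer R\'enyi entropy. \emph{Phys. Rev. Lett.}, 128:050402, 2022.

\bibitem{MT} S. Mehraban and M. Tahmasbi. Improved bounds for testing low stabilizer complexity states. arXiv:2410.24202.

\bibitem{MJ} G. Mitchison and R. Jozsa. Counterfactual computation. \emph{Proc. R. Soc. Lond. A}, 457, 2001.

\bibitem{PWB} H. Pashayan, J. J. Wallman, and S. D. Bartlett. Estimating outcome probabilities of quantum circuits using quasiprobabilities. \emph{Phys. Rev. Lett.}, 115:070501, 2015.

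\bibitem{Petrova} G. Petrova. Rescaled pure greedy algorithm for Hilbert and Banach spaces. \emph{Appl. Comput. Harmon. Anal.}, 41, 2016.

\bibitem{TW} M. Tulsiani and J. Wolf. Quadratic Goldreich--Levin theorems. \emph{SIAM J. Comput.}, 43, 2014.

\bibitem{VdN} M. Van den Nest. Universal quantum computation with little entanglement. \emph{Phys. Rev. Lett.}, 110:060504, 2013. arXiv:1204.3107.

\bibitem{VC} F. Verstraete and J. I. Cirac. Matrix product states represent ground states faithfully. \emph{Phys. Rev. B}, 73:094423, 2006.

\bibitem{Vidal} G. Vidal. Efficient classical simulation of slightly entangled quantum computations. \emph{Phys. Rev. Lett.}, 91:147902, 2003.

\bibitem{WL} H. Wang and Y. Li. Efficient Pauli truncation from operator stabilizer R\'enyi entropy. arXiv:2611.07545.

\end{thebibliography}

\appendix

\section{Dense affine subspaces of listed sets}\label{app:pfr}

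We prove Lemma \ref{lem:cover} by carrying out the iteration indicated in \cite[Remark 2.3]{GGMT} on explicit probability tables, with a pruning step that keeps these tables small.

For $\F^n$-valued random variables, let $\ent$ denote entropy and $\mi$ mutual information. The Ruzsa distance is $d[X;Y]=\ent[X'+Y']-\frac12\ent[X]-\frac12\ent[Y]$, where $X',Y'$ are independent copies of $X,Y$. Distances between conditioned variables are averaged over the values of the conditions. We write $\mathsf U_W$ for a uniform variable on $W$, and use the following facts from \cite[Theorem 1.8, Section 4 and Appendix A]{GGMT}.
\begin{enumerate}
\item[(E1)] $d$ is symmetric, satisfies the triangle inequality, and $\abs{\ent[X]-\ent[Y]}\le2d[X;Y]$.
\item[(E2)] For independent variables, $\ent[X+Y+Z]\le\ent[X+Y]+\ent[Y+Z]-\ent[Y]$.
\item[(E3)] For independent $Y_1,\dots,Y_4$ with sum $S$,
\begin{multline*}
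 d[Y_1+Y_3;Y_2+Y_4]+d[Y_1\,|\,Y_1+Y_3\,;\,Y_2\,|\,Y_2+Y_4]\\
 +\mi[Y_1+Y_2:Y_1+Y_3\,|\,S]=d[Y_1;Y_2]+d[Y_3;Y_4].
\end{multline*}
\item[(E4)] For any jointly distributed $X,Y$, and $Z=X+Y$,
\[
 \sum_z\Pr(Z=z)\,d\bigl[(X|Z=z);(Y|Z=z)\bigr]\le2\ent[X]+2\ent[Y]+2\ent[Z]-3\ent[X,Y].
\]
\item[(E5)] For any $X,Y$ there is a subspace $F$ with $d[X;\mathsf U_F]\le6\,d[X;Y]$.
\end{enumerate}
If $\pi$ is the quotient map by a subspace $W$, then $\ent[X+\mathsf U_W]=\ent[\pi X]+\dim W$ for independent summands, and hence
\begin{equation}\label{eq:quot}
 2\,d[X;\mathsf U_W]=\ent[\pi X]+\bigl(\dim W-\ent[X\,|\,\pi X]\bigr).
\end{equation}
Both terms on the right are nonnegative.

Given the laws of $X_1,X_2$, take independent $X_1,\dots,X_4$, with $X_3$ distributed as $X_1$ and $X_4$ as $X_2$. A \emph{descendant} is the law of a sum of some of these four variables, conditioned on the values of at most two other such sums. All descendants can be tabulated in time polynomial in $n$ and the support sizes. The next lemma is the decrement argument of \cite{GGMT}, without optimized constants.

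\begin{lemma}\label{lem:decr}
If $k=d[X_1;X_2]>0$, then there are descendants $Y_1,Y_2$ with $d[Y_1;Y_2]\le\frac9{10}k$ and $d[X_1;Y_1]=O(k)$.
\end{lemma}

\begin{proof}
Let $Z_j=X_1+X_j$, so that $S=X_1+\dots+X_4=Z_2+Z_3+Z_4$. Apply (E3) to the orderings $(X_1,X_2,X_3,X_4)$, $(X_1,X_2,X_4,X_3)$ and $(X_1,X_4,X_3,X_2)$. Each right-hand side equals $2k$. Hence either one of the six distances on the left is at most $\frac67k$, or all three quantities $\mi[Z_i:Z_j\,|\,S]$, $2\le i<j\le4$, are at most $\frac27k$.

In the second case, apply (E4) to $Z_2,Z_3$ conditionally on $S$, and average. Given $S$, any two of $Z_2,Z_3,Z_4$ determine the third, so the right-hand side is the sum of the three mutual informations.

In both cases we obtain a random pair of descendants with $\E\,d[Y_1;Y_2]\le\frac67k$. Here $Y_1$ is the law of a variable $Y$ given a condition $\Lambda$, where $(Y|\Lambda)$ is one of $Z_j$, $(X_1|Z_j)$ and $(Z_2|Z_4,S)$.

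Let $h=\ent[X_1]$. By (E1) and (E2), every sum of one, two or three independent copies of $X_1$ or $X_2$ has entropy $h+O(k)$. Moreover,
\[
 \ent[X_1|Z_j]=\ent[X_1]+\ent[X_j]-\ent[Z_j]\ge h-O(k),\qquad\ent[Z_2|Z_4,S]\ge\ent[X_1|Z_4],
\]
where the last inequality follows by conditioning further on $X_2,X_3$. With an independent copy $X'$ of $X_1$, we conclude that
\[
 \E\,d[X_1;Y_1]\le\ent[X'+Y]-\tfrac12h-\tfrac12\ent[Y|\Lambda]\le O(k).
\]
By Markov's inequality, $d[Y_1;Y_2]\le\frac9{10}k$ holds with probability at least $\frac1{21}$, while $d[X_1;Y_1]$ exceeds $22$ times its mean with probability at most $\frac1{22}$. Some pair therefore has both properties.
\end{proof}

\begin{lemma}\label{lem:one}
Let $\abs A\le N$ and $\kappa\in(0,\frac12]$, and suppose that $\abs{A\cap U}\ge\kappa N$ for some affine subspace $U$ with $\abs U\le N$. In time $\poly(n,N,1/\kappa)$, and with probability at least $(N/\kappa)^{-O(1)}$, one finds an affine subspace $V$ with $\abs V\le\kappa^{-O(1)}N$ and $\abs{A\cap V}\ge\kappa^{O(1)}N$.
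\end{lemma}

\begin{proof}
Let $k_0=\log(1/\kappa)\ge1$.

\emph{Initialization.} Call $z$ popular if $A_z=A\cap(A+z)$ has at least $\kappa^2N/2$ elements. There are at most $2N/\kappa^2$ popular points. The pairs in $(A\cap U)^2$ have at most $N$ different sums, so at least $\kappa^2N^2/2$ of them have a popular sum. Let $(X,Y)$ be uniform on all pairs in $A^2$ with popular sum. Then
\[
 \ent[X],\ \ent[Y],\ \ent[X+Y]\le\log N+O(k_0),\qquad\ent[X,Y]\ge2\log N-O(k_0).
\]
Given $X+Y=z$, both variables are uniform on $A_z$. By (E4), there is a popular $z$ such that $X^0=\mathsf U_{A_z}$ satisfies $d[X^0;X^0]=O(k_0)$. We find it by enumeration.

\emph{Iteration.} For a variable $Y$, let $Y^\flat$ be $Y$ conditioned on taking a value of probability at least $2^{-100\ent[Y]}$. By Markov's inequality this event has probability at least $0.99$, and $Y^\flat$ takes at most $2^{100\ent[Y]}$ values. Conditioning on the indicator of the event does not increase $\ent[X+Y]$ for independent $X$, and it decreases $\ent[Y]$ by at most one. Since distances are nonnegative,
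\begin{equation}\label{eq:prune}
 0.99\,d[X;Y^\flat]\le d[X;Y]+\tfrac12\qquad\text{for every }X .
\end{equation}

Start with $X_1=X_2=X^0$. While $k=d[X_1;X_2]\ge40$, find a pair of descendants that minimizes $d[X_1;Y_1]$ subject to $d[Y_1;Y_2]\le\frac9{10}k$, and replace $(X_1,X_2)$ by $(Y_1^\flat,Y_2^\flat)$. Lemma \ref{lem:decr} and \eqref{eq:prune} give
\[
 d[Y_1^\flat;Y_2^\flat]\le0.92\,k+1.02\le0.95\,k,\qquad d[X_1;Y_1^\flat]=O(k).
\]
Thus $k$ decreases geometrically from $O(k_0)$. By the triangle inequality, all selected variables, before and after pruning, are at distance $O(k_0)$ from $X^0$. Their entropies are at most $\log N+O(k_0)$ by (E1). The pruned tables hence have $(N/\kappa)^{O(1)}$ entries, and the iteration takes polynomial time.

\emph{Extraction of a subspace.} Let $X$ be the final $X_1$. By (E5), there is a subspace $F$ with $d[X;\mathsf U_F]\le240$, and $\dim F=O(\log(N/\kappa))$ by (E1). The right-hand side of \eqref{eq:quot} for $W=F$ is an average over the cosets of $F$. Hence some coset $F'$ satisfies
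\[
 \Pr(X\in F')\ge2^{-480},\qquad\ent[X\,|\,X\in F']\ge\dim F-480 .
\]
If an affine subspace of codimension $j$ in $F'$ has conditional probability $p$, then this entropy is at most $1+\dim F-pj$. Thus $p\le\frac12$ whenever $j\ge962$.

Draw independent samples $x_0,\dots,x_m$ of $X$, where $m=O(\log(N/\kappa))$ is at least $4\dim F$, and let $W$ be the span of the differences $x_i-x_0$. With probability at least $2^{-480(m+1)}=(N/\kappa)^{-O(1)}$, all samples lie in $F'$. Condition on this event. As long as the span has codimension at least $962$ in $F$, each new sample enlarges it with probability at least $\frac12$. The expected number of samples after $x_0$ needed to reach smaller codimension is therefore at most $2\dim F$. So with conditional probability at least $\frac12$, the subspace $W$ has codimension $O(1)$ in $F$.

In that case $d[\mathsf U_F;\mathsf U_W]=O(1)$, and hence $d[X^0;\mathsf U_W]=O(k_0)$. By (E1), $\abs W\le\kappa^{-O(1)}N$. By \eqref{eq:quot}, the image of $X^0$ modulo $W$ has entropy $O(k_0)$. Its most likely value is a coset $V$ that contains at least $\kappa^{O(1)}\abs{A_z}\ge\kappa^{O(1)}N$ points of $A$.
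\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
Apply Lemma \ref{lem:one} with $\kappa/2$ in place of $\kappa$, abandoning any run that exceeds its time bound. For a suitable absolute constant $C$, a successful run gives $\abs V\le\kappa^{-C}N$ and $\abs{A\cap V}\ge\kappa^CN$, and both conditions can be checked. Repeat the procedure $(N/\kappa)^{O(1)}\log(1/\delta)$ times, so that under its hypothesis it fails with probability at most $\delta/(\kappa^{-C}+1)$. If some $V$ passes the check, add it to the list, remove its points from $A$, and start again with the same $N$. Otherwise stop.

The list has at most $\kappa^{-C}$ members. With probability at least $1-\delta$, the final remainder of $A$ has fewer than $\kappa N/2$ points in every affine subspace $U$ with $\abs U\le N$. If such a $U$ originally contained at least $\kappa N$ points of $A$, then at least $\kappa N/2$ of them were removed. Some member of the list thus contains at least $\kappa^{C+1}N/2\ge\kappa^{C+2}N$ of them, and we can take $C_2=C+2$.
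\end{proof}

\end{document}
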